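\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\rr}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\gl}{\lambda}
\newcommand{\gL}{\Lambda}
\newcommand{\gs}{\sigma}
\newcommand{\D}{\partial}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\lap}{\lessapprox}
\newcommand{\gap}{\gtrapprox}

\newtheorem{Th}{Theorem}[section]
\newtheorem{Lem}[Th]{Lemma}
\newtheorem{Prop}[Th]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[Endpoint bounds for oscillatory integral operators]{Endpoint $L^2$ bounds for oscillatory integral operators with polynomial phases in several variables}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Oscillatory integral operators, endpoint estimates, semialgebraic sets}
\maketitle

\section{Introduction}

Let $S$ be a real phase on $\rr^n\times\rr^m$, let $\chi$ be a smooth cut-off supported near the origin with $\chi(0,0)\ne0$, and put
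\begin{equation}\label{operator}
T_\gl f(x)=\int_{\rr^m}e^{i\gl S(x,y)}\chi(x,y)f(y)\,dy .
\end{equation}
Denote by $\delta$ the supremum of all $\delta'$ such that the $L^2$ norm of $T_\gl$ is $O(\gl^{-\delta'})$ as $\gl\to\infty$. By definition,
\begin{equation}\label{epsloss}
\|T_\gl\|\le C_\eps\gl^{-\delta+\eps}.
\end{equation}
This paper is about removing the $\eps$.

When $S''_{xy}$ has full rank, $\delta=\min(n,m)/2$ and there is no loss, by H\"ormander \cite{Hor}. The degenerate problem is solved for $n=m=1$. Phong and Stein \cite{PS} proved $\|T_\gl\|\le C\gl^{-\delta}$ for analytic phases and read $\delta$ off the Newton polygon. For smooth phases, the work of Seeger \cite{See} gave that exponent with a loss of $\eps$. Rychkov \cite{Ry} reduced the loss to at most a power of $\log\gl$, and Greenblatt \cite{Gr} eliminated it.

In more variables, endpoint estimates have been obtained for special classes of phases. These include canonical relations with singularities of low order (see the survey \cite{GS}), homogeneous polynomials satisfying genericity conditions (Tang \cite{Tang}; Greenleaf, Pramanik and Tang \cite{GPT}; Lang and Tang \cite{LT}), and certain product and binomial phases in $2+1$ variables (Xu \cite{Xu}; Cho, Lee and Yang \cite{CLY}). For a scalar integral, resolution of singularities shows that only a power of the logarithm can be lost. That argument does not apply to \eqref{operator}, because a resolution mixes $x$ with $y$.

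We show that the loss is at most a power of the logarithm for every polynomial phase with $\delta\le1$, in any number of variables.

\begin{Th}\label{main}
Let $S$ be a real polynomial on $\rr^n\times\rr^m$. There are a neighborhood $U$ of the origin and a rational number $\gamma$ such that, whenever $\operatorname{supp}\chi\subset U$ and $\chi(0,0)\ne0$, we have $\min(\delta,1)=\gamma$ and
\begin{equation}\label{main1}
\|T_\gl\|\le C\gl^{-\gamma}(\log\gl)^C,\qquad\gl\ge3.
\end{equation}
In particular, if $\min(n,m)\le2$, then $\|T_\gl\|\le C\gl^{-\delta}(\log\gl)^C$ for every polynomial $S$. For given $n$, $m$ and $\deg S$, only finitely many values of $\gamma$ occur.
\end{Th}

Thus all polynomial phases in $2+2$, and more generally $n+2$, variables are covered. The logarithm cannot be omitted: for $S=x_1x_2y$ the norm is comparable to $\gl^{-1/2}(\log\gl)^{1/2}$, see \cite{Tang,Xu}.

The exponent comes from a finite-dimensional testing problem. Let $I=(0,1)$. From now on, unless $\chi$ is mentioned, $T_\gl$ is the operator with kernel $e^{i\gl S}$ on $I^n\times I^m$. A \emph{configuration} consists of sets $A\subset I^n$, $B\subset I^m$ of positive measure and real functions $a$ on $A$, $b$ on $B$. Its \emph{ratio} is
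\[
\frac{|E|}{\sqrt{|A|\,|B|}},\qquad
E=\{(x,y)\in A\times B:\ |\gl S(x,y)-a(x)-b(y)|\le1\}.
\]
Let $K_D(\gl)$ be the supremum of the ratios of all semialgebraic configurations of complexity at most $D$ (defined in Section 2).

\begin{Th}\label{testing}
There are constants $D$ and $C$, depending only on $n$, $m$ and $\deg S$, such that for all polynomials $S$ with coefficients in $[-1,1]$ and all $\gl\ge3$,
\[
\|T_\gl\|\le C(\log\gl)^CK_D(\gl),\qquad
K_D(\gl)\le\frac C\gl\int_0^\gl\|T_\mu\|\,d\mu .
\]
\end{Th}

The essential point is that $D$ does not depend on $\gl$. Because of this, $K_D$ is a power of $\gl$ up to logarithms, and Theorem \ref{main} follows.

The proof goes as follows. Section 2 collects facts about semialgebraic sets whose complexity is a power of $\log\gl$. In Section 3 we prove the first inequality of Theorem \ref{testing} with $D$ replaced by such a power. We test the top singular functions of $T_\gl$ against semialgebraic chirps. Applying $T_\gl$ to a chirp raises its complexity, and a Taylor approximation brings the complexity back down. The approximation is modeled on Yomdin's reparametrization method \cite{Yom}, in the polynomial form of Binyamini and Novikov \cite{BN}. The passage from oscillation to sublevel sets is a version of the stationary set method of Basu, Guo, Zhang and Zorin-Kranich \cite{BGZZ}.

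The main difficulty is to pass from complexity $(\log\gl)^C$ to bounded complexity. A Taylor expansion of fixed order cannot do this without losing a power of $\gl$. We regard a test function as a $q$-parameter family of pieces of bounded complexity, and remove one parameter each time we pass to the other side of the operator. This rests on Proposition \ref{flows} in Section 4. There a set is thickened, up to a discriminant, in the directions which functions of bounded complexity do not yet detect. Each thickening produces one new coordinate function, so the process ends after boundedly many steps. The use of Jacobians to adapt vector fields to a set is inspired by Gressman \cite{Gress}, and the idea of replacing near-extremal sets by balls of vector fields by Tao and Wright \cite{TW}.

In Section 5 we carry out the removal of a parameter, and in Section 6 we prove the two theorems.

\emph{Remark.} We do not obtain an endpoint estimate when $\delta>1$. Our testing quantity cannot see that range, since always $K_D(\gl)\ge c/\gl$. We also do not treat analytic phases, and we do not determine the power of the logarithm.

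\section{Semialgebraic sets of moderate complexity}

A set has \emph{complexity} at most $D$ if it is a Boolean combination of at most $D$ polynomial inequalities of degree at most $D$, with arbitrary real coefficients. The complexity of a function is that of its graph. The number of variables will always be bounded. We may therefore use the standard fact \cite{BPR} that quantifier elimination, cylindrical decomposition, semialgebraic choice and differentiation increase the complexity at most polynomially.

In Sections 2--5, $\gl$ runs through a sequence tending to infinity, which we may replace by subsequences. All objects, including $S$, may depend on $\gl$. Put $\gL=\log\gl$. We write $a\lesssim b$ for $a\le Cb$, and $a\lap b$ for $a\le\gL^Cb$, with $C$ independent of $\gl$. We write $a\simeq b$ if $a\lap b\lap a$. A set or function is \emph{simple} if its complexity is $O(1)$, and \emph{moderate} if its complexity is $\lap1$.

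For a differential form, $|\cdot|$ denotes the largest modulus of a coefficient. If $\Phi:I^M\to\rr^k$ is moderate, then Fubini's theorem and the area formula give
\begin{equation}\label{density}
|\Phi^*(dy_1\wedge\dots\wedge dy_k)|\ge V\quad\Longrightarrow\quad
\Phi_*(\text{Lebesgue measure})\text{ has density}\lap1/V.
\end{equation}

A \emph{tower} in $A\subset\rr^k$ is a map $\Gamma:I^k\to A$ of the form
\begin{equation}\label{tower}
\Gamma_j(u)=\alpha_j(u_1,\dots,u_{j-1})+\ell_ju_j,
\end{equation}
with constants $\ell_j>0$. Let $|A|_*$ be the supremum of $\ell_1\cdots\ell_k$ over all towers in $A$, or $0$ if there are none. The existence of a tower with given $\ell_j$ is a first-order condition: there is an interval of length $\ell_1$, over each point of which there is an interval of length $\ell_2$, and so on. Hence, unlike $|A|$, the quantity $|A|_*$ depends semialgebraically on parameters. Towers in moderate sets will always be chosen moderate.

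\begin{Lem}\label{towers}
If $A\subset[-\gl^C,\gl^C]^k$ is moderate and $|A|\ge\gl^{-C}$, then $|A|_*\simeq|A|$.
\end{Lem}

\begin{proof}
Clearly $|A|_*\le|A|$. Each fiber of $A$ in the last variable consists of $\lap1$ intervals. Discard the fibers in which all intervals are shorter than $\gl^{-C'}$, with $C'$ large. Sort the other base points by the dyadic length of the longest interval. One of the $O(\gL)$ classes carries a fraction $\gap1$ of $|A|$, and we apply induction to it.
\end{proof}

\begin{Lem}\label{regular}
Let $\Omega\subset[-\gL^C,\gL^C]^k$ be moderate with $|\Omega|\gap1$, and let finitely many moderate functions $h$ be given on $\Omega$. Then $\Omega$ contains a cube of side $\gap1$ such that each $h$ continues holomorphically to a complex neighborhood of the cube of radius $\gap1$, and satisfies there $|h-c_h|\le|c_h|/10$ for some constant $c_h$. In particular, $|\nabla h|\lap|h|$ on the cube.
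\end{Lem}

\begin{proof}
The boundary of $\Omega$ and the points where some $h$ is not analytic lie on a hypersurface of degree $\lap1$. By Wongkew's bound \cite{Won} for the volume of its neighborhoods, $\Omega$ contains a cube of side $\gap1$ which avoids it. On this cube each $h\not\equiv0$ satisfies an irreducible algebraic equation of degree $\lap1$. Let $P$ be the product of the leading coefficients, constant terms and discriminants of these equations.

Take a point where $|P|$ is maximal on the concentric cube of half the size. By Markov's inequality, $P$ has no zeros in a complex ball of radius $\gap1$ about this point. So each $h\not\equiv0$ is holomorphic and zero-free in that ball. On any segment, $\operatorname{Re}h$ either vanishes identically or has $\lap1$ zeros. Hence $\arg h$ has oscillation $\lap1$, and $|\nabla\log h|\lap1$ on the ball of half the radius. A smaller cube has the required properties.
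\end{proof}

The constants in this lemma depend only on the bounds for the size, measure and complexity of the data. Applying it to the set where $|\nabla h|/|h|$ is large, we see that for a moderate $h$ on $I^k$ and any fixed $j$,
\begin{equation}\label{logder}
|\nabla h|\lap|h|\quad\text{outside a set of measure }\gL^{-j}.
\end{equation}

The next lemma is a Remez inequality for algebraic functions; compare \cite{Bru}.

\begin{Lem}\label{remez}
Let $g_1,\dots,g_M$, $M=O(1)$, be simple functions on $[-1,1]^k$ which continue holomorphically to the complex ball of radius $10k$ about $0$. Let $f$ be a polynomial of degree at most $j$ in them, $j\ge1$. If $\mathcal V\subset[-1,1]^k$ has measure at least $\eps$, then
\[
|f(0)|\le(C/\eps)^{Cj}\sup_{\mathcal V}|f|.
\]
\end{Lem}

\begin{proof}
Assume $f(0)\ne0$. Choose a line through $0$ meeting $\mathcal V$ in measure $\gtrsim\eps$, and restrict $f$ to its complexification. By B\'ezout's theorem, $f$ has $O(j)$ zeros in the disc of radius $5k$. Also, on every segment $\operatorname{Re}f$ has $O(j)$ zeros or vanishes identically. Write $f=Pf_1$, where the polynomial $P$ carries the zeros. Then $\arg f_1$ has oscillation $O(j)$ in that disc, so $\log|f_1|$ has oscillation $O(j)$ in the disc of radius $k$. Now apply the classical Remez inequality to $P$.
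\end{proof}

In the last lemma of this section, the degree of the approximating polynomials does not depend on the complexity of the data.

\begin{Lem}\label{approx}
Fix $L,L'>0$. Let $A\subset I^k$ be moderate, and let $\lap1$ uniformly moderate functions $h$ on $A$ be given, with $|h|\le\gl^{L'}$. Up to a set of measure $\lap\gl^{-L}$, the set $A$ is a disjoint union of $\lap1$ sets $\Gamma(I^k)$ with the following properties.

\textup{(1)} $\Gamma$ has the form \eqref{tower}, except that $\ell_j$ is now a function of $u_1,\dots,u_{j-1}$. It is at least $\gl^{-3L}$ and varies by at most a factor of $2$.

\textup{(2)} The functions $\alpha_j$, $\ell_j$ and $h\circ\Gamma$ are within $\gl^{-L'}$ of polynomials of degree at most $C_0\gL$, where $C_0$ depends only on $k$ and $L'$.
\end{Lem}

\begin{proof}
Let $r$ be an integer close to a large multiple of $\gL$, the multiple depending on $L'$. If $P(y,h)=0$, then $\D_k^jh$ is a polynomial in $(y,h)$ of degree $O(j\deg P)$, divided by $P_h^{2j-1}$. So the derivatives of order $j\le r+1$ are uniformly moderate. Decompose $A$ into $\lap1$ bands $\alpha(y')<y_k<\alpha'(y')$ on which all these derivatives have constant sign. Comparing $\D_k^jh$ with a finite difference, taken on the side where $|\D_k^jh|$ increases, we get
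\[
|\D_k^jh|\le\gl^{L'}(2j/\rho)^j,\qquad j\le r,
\]
where $\rho$ is the distance from $y_k$ to the ends of the fiber.

Discard the fibers shorter than $\gl^{-L}$, and split the base according to the dyadic size of $\alpha'-\alpha$. Discard a fraction $\gl^{-L}$ at both ends of each fiber. Cut the rest, in fixed proportions, into $O(\gL)$ intervals whose length is comparable to, and at most $1/20$ of, their distance to the ends.

In the normalized coordinate $u_k$ on such an interval, the $j$th Taylor coefficient of $h$ is at most $2^{-j}\gl^{L'}$. The remainder of order $r$ is at most $\gl^{-L'-1}$. The Taylor coefficients, the left endpoint and the length of the interval are moderate functions of $y'$. Apply induction on $k$ to them, with $L'+1$ in place of $L'$.
\end{proof}

\section{From the norm of $T_\gl$ to incidences}

We write $T=T_\gl$ and assume that the coefficients of $S$ lie in $[-1,1]$. The aim of this section is the following statement.

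\begin{Prop}\label{moderateconf}
If $\|T\|\ge1/\gl$, there is a moderate configuration with $|a|,|b|\lesssim\gl^2$ whose ratio is $\gap\|T\|$.
\end{Prop}

Take unit vectors $f,g$ with $Tf=\|T\|g$ and $T^*g=\|T\|f$. They are bounded by $\gl$ and have Lipschitz constants $O(\gl^2)$. For $h=f$ or $h=g$, put
\[
[h]=\sup|B|^{-1/2}\Bigl|\int_Be^{ib}h\Bigr|.
\]
The supremum is over all sets $B$ and functions $b$ of complexity at most $\gL^{j_0}$ with $|b|\le\gl^2$. The number $j_0=j_0(n,m)$ will be fixed in the next proof. Let $N_0=\max(n,m)$ and $L=2N_0+3$. Testing on a cube of side $c\gl^{-2}$ near a maximum point of $|h|$, we find $\gl^{-N_0}\lesssim[h]\le1$.

\begin{Lem}\label{reset}
For all moderate $A$ and $a$ with $|a|\lesssim\gl^2$,
\[
\Bigl|\int_Ae^{ia}h\Bigr|\lap|A|^{1/2}[h]+\gl^{-L}.
\]
\end{Lem}

\begin{proof}
Splitting $A$ into $O(1)$ parts and subtracting constants, we may assume $|a|\le\gl^2/2$. Remove from $A$ the $\gl^{-L-1}$-neighborhood of the boundary of the unit cube. Apply Lemma \ref{approx} with $L+1$ in place of $L$ and with $L'=3L+4$. The integral over one piece is
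\[
\int e^{ia\circ\Gamma}\,(h\circ\Gamma)\prod_j\ell_j\,du .
\]
Replacing $\alpha_j$, $\ell_j$ and $a\circ\Gamma$ by their polynomial approximations costs $O(\gl^{2-L'})$. The new triangular map is injective, and its image $B$ lies in the unit cube and has measure $\lesssim|A|$. So the new integral has the form $\int_Be^{ib}h$, where $B$ and $b$ have complexity at most $(C_0\gL)^{C(n,m)}$. We take $j_0=C(n,m)+1$. This does not depend on $A$ or $a$.
\end{proof}

\begin{Lem}\label{stationary}
Let $\phi(z,y)$ be a moderate function on a moderate set $E\subset I^k\times I$, with $|\phi|\lesssim\gl^2$. Let $G(z)$ be measurable with $|G|\le\gl$. There are a number $\ell\le1$, a moderate set $E'\subset I^k$ and a moderate function $\phi'$ on $E'$, with $|\phi'|\lesssim\gl^2$, such that
\[
\Bigl|\int_Ee^{i\phi}G\,dy\,dz\Bigr|\lap\ell\Bigl|\int_{E'}e^{i\phi'}G\,dz\Bigr|+\gl^{-L}
\]
and
\[
\bigl|\{y:(z,y)\in E,\ |\phi(z,y)-\phi'(z)|\le1\}\bigr|\gtrsim\ell\qquad(z\in E').
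\]
\end{Lem}

\begin{proof}
The part of $E$ where $|\phi_y|>\gl^C$ has measure $\lap\gl^{2-C}$, and we discard it. Up to another negligible set, the rest consists of $\lap1$ bands $\alpha(z)<y<\alpha'(z)$ with the following properties. The function $\phi_y$ is monotone in $y$. The width $\alpha'-\alpha$ is within a factor $2$ of a constant $w\le1$. Either $|\phi_y|$ is within a factor $2$ of a constant $\mu\ge1$, or $|\phi_y|\le1$, in which case we put $\mu=1$.

Take the band with the largest contribution and set $\ell=\min(w,1/\mu)$. Every point of a closed fiber has next to it an interval of length $\gtrsim\ell$, inside the band, on which $\phi$ changes by at most $1$.

If $w\le1/\mu$, we write
\[
\int_\alpha^{\alpha'}e^{i\phi}dy=(\alpha'-\alpha)\int_0^1e^{i\phi(z,\alpha+v(\alpha'-\alpha))}\,dv .
\]
Otherwise we write
\[
\int_\alpha^{\alpha'}e^{i\phi}dy=\Bigl[\frac{e^{i\phi}}{i\phi_y}\Bigr]_\alpha^{\alpha'}+i\int_\alpha^{\alpha'}e^{i\phi}\,d\Bigl(\frac1{\phi_y}\Bigr),
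\]
and use $v=\mu/\phi_y$ as the variable in the last integral. In both cases we obtain a superposition, of total mass $O(\ell)$, of functions $p(z)e^{i\phi(z,\eta(z))}$. Here $p$ and $\eta$ are uniformly moderate, $p$ is real and $|p|\le1$. Write $p$ as a superposition of indicators of its level sets. The term of the resulting superposition with essentially the largest integral against $G$ gives $E'$ and $\phi'$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{moderateconf}]
By symmetry we may assume $[f]\ge[g]$. Choose $B$ and $b$ with $|\int_Be^{-ib}\bar f|\ge\frac12|B|^{1/2}[f]$. Then $|B|^{1/2}\gtrsim\gl^{-N_0-1}$, and
\[
\|T\|\int_Be^{-ib}\bar f\,dy=\int_{I^n}\int_Be^{i(\gl S-b)}\,dy\;\bar g(x)\,dx .
\]
Apply Lemma \ref{stationary} successively to $y_m,\dots,y_1$, and let $d$ be the product of the numbers $\ell$. We obtain moderate $A$ and $a$ such that
\begin{equation}\label{deg}
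\bigl|\{y\in B:|\gl S(x,y)-a(x)-b(y)|\le m\}\bigr|\gtrsim d\qquad(x\in A).
\end{equation}
By Lemma \ref{reset},
\[
\|T\|\,|B|^{1/2}[f]\lap d\,|A|^{1/2}[g]+\gl^{-L}.
\]
The left side is $\gtrsim\gl^{-L+1}$, so the error can be absorbed. Hence $\|T\|\lap d|A|/\sqrt{|A||B|}$. In view of \eqref{deg}, adding a suitable bounded constant to $a$ gives the required configuration.
\end{proof}

\section{Tame functions and vector fields}

We now work with points $(t,\xi)\in\rr^q\times\rr^N$. A function is \emph{tame} if it has the form
\[
F(t,\xi)=\Phi(\vartheta(t),\xi),
\]
where $\Phi$ is simple and $\vartheta$ is moderate. Thus $F$ may be complicated in $t$, but it has bounded complexity in $\xi$. It has \emph{level} $j$ if $\Phi$ has at most $j$ variables and complexity at most $j$, and $\vartheta$ has complexity at most $\gL^j$. Tame sets, maps and vector fields are defined accordingly. Derivatives are understood almost everywhere. We need three facts.

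(T1) Composition, quantifiers, inversion and choice in the variables $\xi$, with $t$ as a parameter, preserve tameness.

(T2) Given finitely many tame functions and sets, there are tame functions $h_0(t)$ and $h_1(t,\xi)$, nonzero almost everywhere, with the following properties. The function $h_0$ is a polynomial, and $h_1$ is a polynomial in $\xi$ with coefficients analytic where $h_0\ne0$. On $\{h_0h_1\ne0\}$ the given functions are analytic, and the indicators of the given sets are locally constant.

(T3) Derivatives of tame functions are tame. Moreover, for a tame function $h$ and a tame vector field $Z$, there are finitely many tame functions $g_\nu$ with the following property. For every $j\ge1$, the function $Z^jh$ is almost everywhere a polynomial of degree $O(j)$ in the $g_\nu$, with coefficients depending only on $t$.

The first fact is clear. For (T2), take a cylindrical decomposition of the $(\vartheta,\xi)$-space. Let $h_0$ vanish where $\vartheta(t)$ is not analytic or changes cell. Let $h_1$ vanish on the cells whose fibers in $\xi$ are not open.

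For (T3), note that a tame $F$ satisfies an equation $P(t,\xi,F)=0$. Here $P$ is a polynomial of bounded degree in $(\xi,F)$, square-free in $F$, with coefficients moderate in $t$. Each first derivative of $F$ is $-(\D P)/P_F$. For the $g_\nu$ take the coordinates $\xi$, the function $h$, the components of $Z$, and the corresponding functions $1/P_F$.

\smallskip
We fix the following data:

\noindent$\bullet$ a tame set $\cC\subset I^q\times[-\gl^C,\gl^C]^N$;

\noindent$\bullet$ tame functions $z=(z_1,\dots,z_q)$ such that $(z,\xi)$ are local coordinates almost everywhere on $\cC$, together with the coordinate fields $Z_i=\D/\D z_i$, $1\le i\le l$, for some $l\le q$;

\noindent$\bullet$ a moderate injective map $t\mapsto\tau(t)\in I^q$, defined on the projection of $\cC$;

\noindent$\bullet$ a differential form $\omega$ with constant coefficients, and a number $W\ge0$.

A \emph{frame of order $k$} consists of a moderate submersion $e:I^M\to\cC$ and a tame map $\beta=(\tau,Q_1,\dots,Q_k)$ satisfying three conditions.

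(F1) $|\beta\circ e|\lap1$ and $|e^*(d\beta_1\wedge\dots\wedge d\beta_{q+k})|\gap1$.

(F2) $|e^*\omega|\gap W$.

(F3) For every $j$ there is a $C$ such that, for every tame $F$ of level $j$ and every $i$, we have $|Z_iF|\le\gL^C|F|$ at $e(\gs)$ for all $\gs$ outside a set of measure $\gL^{-j}$.

To \emph{shrink} a frame is to restrict $e$ to a subcube of side $\gap1$ and rescale. This preserves (F1)--(F3). By Lemma \ref{regular}, a moderate condition which holds on a set of measure $\gap1$ holds everywhere after shrinking. Likewise, any given moderate function $h$ of $\gs$ becomes nearly constant, with $|\nabla h|\lap|h|$. Since $e$ is a submersion, it pulls null sets back to null sets.

\begin{Prop}\label{flows}
Let $(e,\tau)$ be a frame of order $0$.

\textup{(a)} There are a tame map $\beta=(\tau,Q_1,\dots,Q_N)$, a cube $\cQ\subset\rr^{q+N}$ of side $\gap1$, and an analytic map $\psi:\cQ\to\cC$ with $\beta\circ\psi=\mathrm{id}$, such that
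\[
|Z_i\beta|\lap1\ \text{ on }\psi(\cQ),\qquad|\psi^*\omega|\gap W\ \text{ on }\cQ.
\]
The map $\psi$ is tame, with $\tau$ in the role of $t$.

\textup{(b)} Let finitely many tame functions $h$ be given, with $|h|\le1$ on $\cC$. There are a number $H\lap1$ and a subcube of $I^M$ of side $\gap1$ such that, for almost every $\gs$ in it,
\begin{equation}\label{allorders}
|Z_1^jh(e(\gs))|\le j!\,H^j\qquad\text{for all }j\ge1.
\end{equation}
\end{Prop}

Part (b) turns the information of finite order in (F3) into information of all orders.

\begin{proof}
In Steps 1--3 we pass from a frame $(e,\beta)$ of order $k<N$ to a frame of order $k+1$.

\emph{Step 1. Coordinates in which the fields are Lipschitz.}
Put $r=q+N$. Let $\cF$ consist of the functions $Z_1^{\alpha_1}\cdots Z_l^{\alpha_l}F$, where $0\le\alpha_i<r$ and $F$ is one of the $\beta_j$ or $\gl^{-C}\xi_j$. By (F3), after shrinking, they are all $\lap1$ on the image of $e$.

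Choose $p=(p_1,\dots,p_{N-k})$ from $\cF$ so that the Jacobian of $w=(\beta,p)$ has the largest modulus. After shrinking, the same choice works at all points of the image. The Jacobian is nonzero, by (F1) and because $d\tau$ and $d\xi$ span the cotangent space. By Cramer's rule, in the coordinates $w$,
\begin{equation}\label{cramer}
|\D F/\D p_j|\le1\qquad(F\in\cF).
\end{equation}

We claim that, after shrinking, also
\begin{equation}\label{lipschitz}
|\D_p(Z_iw)|\lap1\quad\text{on the image of }e.
\end{equation}
Write $Z=Z_i$. The fields commute, so each component of $Zw$ either belongs to $\cF$, or equals $Z^rF$ with $F,ZF,\dots,Z^{r-1}F\in\cF$. In the second case we use the classical factorization of a linear differential operator in terms of its solutions. Let $f_1,\dots,f_r$ be the partial derivatives of $F$ in the coordinates $(z,\xi)$. Define
\[
L_0=1,\qquad \varphi_\nu=L_{\nu-1}f_\nu,\qquad L_\nu=\Bigl(Z-\frac{Z\varphi_\nu}{\varphi_\nu}\Bigr)L_{\nu-1},
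\]
where the quotient is taken to be $0$ wherever $\varphi_\nu$ vanishes identically. The operator $L_r$ is monic of order $r$ and annihilates all the $f_\nu$. Its coefficients are polynomials in the quotients $Z^j\varphi_\nu/\varphi_\nu$, so they are $\lap1$ by (F3). Since $Z$ commutes with the coordinate derivatives,
\[
d(Z^rF)=\sum_{j<r}c_j\,d(Z^jF),\qquad|c_j|\lap1 .
\]
Together with \eqref{cramer}, this proves \eqref{lipschitz}.

\emph{Step 2. Thickening.}
Let $G$ be the tame subset of $\cC$ on which $w$ is analytic with nonzero Jacobian and the bound \eqref{lipschitz} holds. On $G$ the map $w$ is $O(1)$-to-one. Ordering the preimages lexicographically, we split $G$ into $O(1)$ tame sets on which $w$ is injective. After shrinking, one of them contains the image of $e$. We call it $G$, and we let $\psi:w(G)\to G$ be the inverse of $w$.

For fixed $\beta$, the slice $\{p:(\beta,p)\in w(G)\}$ is simple. So are the following functions of $p$: the components of $(Z_iw)\circ\psi$, the coefficients of $\psi^*\omega$, and the functions $g_\nu\circ\psi$ which (T3) attaches to $Z_1$ and the given $h$'s. Choose a nonzero real polynomial $\Delta(\beta,\cdot)$ in $p$, of bounded degree, as follows. It vanishes on the boundary of the slice and wherever one of these functions is not analytic. It is divisible by the leading coefficients and discriminants of square-free algebraic equations for these functions. It is also divisible by $p_1-\gL^{C'}$, where $\gL^{C'}>|p\circ e|$. By (T1) we can choose $\Delta$ so that $\Delta\circ w$ is tame.

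Let $\rho(\gs)$ be the distance from $p(e(\gs))$ to the complex zero set of $\Delta(\beta(e(\gs)),\cdot)$. It is positive almost everywhere, and $\rho\lap1$. The real part of the ball of radius $\rho(\gs)$ about $p(e(\gs))$ lies in the slice, and all the listed functions continue holomorphically to the ball. After shrinking, $\rho$ and $|\Delta\circ w\circ e|$ are within a factor $2$ of positive constants $\rho_0$ and $\Delta_0$.

With a small constant $c>0$ and $v\in[-1,1]^{N-k}$, define
\[
w^+(\gs,v)=w(e(\gs))+(0,c\rho_0v),\qquad e^+=\psi\circ w^+,\qquad Q_{k+1}=\frac{\Delta\circ w}{\Delta_0}.
\]
Note that $\beta\circ e^+=\beta\circ e$. In particular, $t$ does not depend on $v$.

\emph{Step 3. The new frame.}
By (F1), $w^+$ is a submersion, and therefore so is $e^+$ almost everywhere.

As a function of $v$, $Q_{k+1}\circ e^+$ is a polynomial of bounded degree. Its modulus at $0$ is comparable to $1$, and its nearest complex zero is at distance comparable to $1/c$. So it is $O(1)$ on the cube, and its gradient is $\gtrsim1$ on at least three quarters of the cube. Since $\beta\circ e^+$ does not depend on $v$, (F1) holds there for $(\beta,Q_{k+1})$.

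For (F2), evaluate $(e^+)^*\omega$ on those coordinate directions in $\gs$ which realize $|e^*\omega|$. For fixed $\gs$ the result is a linear combination of the coefficients of $\psi^*\omega$ at $w^+(\gs,v)$, with weights independent of $v$. At $v=0$ its modulus is $\gap W$. By Lemma \ref{remez} with $j=1$, it remains $\gap W$ on three quarters of the cube.

For (F3), put $u=Z_iw(e^+)-Z_iw(e)$. By the definition of $G$ we have $|u|\lap\rho_0$. We claim that
\begin{equation}\label{lift}
u=dw^+(\zeta,\eta)\quad\text{for some vector with }|\zeta|+|\eta|\lap1.
\end{equation}
Indeed, $|d(w\circ e)|\lap1$ after shrinking. By (F1) we can choose $|\zeta|\lap\rho_0\lap1$ so that $d(\beta\circ e)\zeta$ is the $\beta$-component of $u$. What remains is a vector in the $p$-directions of size $\lap\rho_0$, and this determines $\eta$.

Now let $F$ be tame. Put $F_v=F\circ\psi\bigl(w+(0,c\rho_0v)\bigr)$, extended by zero where it is not defined. These functions are tame, of a level bounded in terms of that of $F$ and independent of $v$. We have $F_v(e(\gs))=F(e^+(\gs,v))$, and by the chain rule and \eqref{lift},
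\[
Z_iF(e^+)=Z_iF_v(e)+d(F\circ e^+)(\zeta,\eta).
\]
The first term is controlled by (F3) for $e$ and Fubini's theorem. The second is controlled by \eqref{logder}. This proves (F3) for $e^+$. After shrinking, $e^+$ and $(\beta,Q_{k+1})$ form a frame of order $k+1$.

\emph{Step 4. Conclusion.}
After $N$ repetitions we have a frame $(e,\beta)$ of order $N$. As before, we may assume that $\beta$ is injective on a tame subset of $\cC$ containing the image of $e$. Let $\psi$ be its inverse. By (F3) we may assume $|Z_i\beta|\lap1$ on the image of $e$. Since $|d(\beta\circ e)|\lap1$, (F2) gives $|\psi^*\omega|\gap W$ at the corresponding points.

By (F1) and \eqref{density}, the image under $\beta\circ e$ of the middle half of the parameter cube has measure $\gap1$. Apply Lemma \ref{regular} to this image and to the functions $\psi$, $(Z_i\beta)\circ\psi$ and $h\circ\psi$. This gives the cube $\cQ$ and proves (a).

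The complex flow of $Z_1$ starting in $\cQ$ exists for a time $\gap1$, and $|h|\le2$ along it. So Cauchy's inequalities give \eqref{allorders} at the points of $\psi(\cQ)$. Since $\beta\circ e$ has Lipschitz constant $\lap1$, it maps some subcube of side $\gap1$ into $\cQ$. Thus (b) holds for the last frame.

It remains to go back one step at a time. Suppose that \eqref{allorders} holds for $e^+$ almost everywhere on a subcube $\Sigma\times\mathcal V$ of side $\gap1$. Fix a generic $\gs\in\Sigma$. By (T3), and because $t$ is independent of $v$, the function $v\mapsto Z_1^jh(e^+(\gs,v))$ is a polynomial of degree $O(j)$ in the functions $g_\nu(e^+(\gs,v))$. These are simple, and they are holomorphic in a large ball by the choice of $\Delta$. Lemma \ref{remez} gives
\[
|Z_1^jh(e(\gs))|\le\gL^{Cj}\,j!\,H^j .
\]
So (b) holds for $e$ on $\Sigma$, with $\gL^CH$ in place of $H$.
\end{proof}

\section{Removing one parameter}

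We first use Proposition \ref{flows}(b) to construct tame coordinates on the fibers $\cC^\xi=\{t:(t,\xi)\in\cC\}$.

\begin{Lem}\label{fibers}
Let $\cC\subset I^q\times[-\gl^C,\gl^C]^N$ be tame. Let $e(\gs',\gs'')$ be a tower in $\cC$ with Jacobian at least $\gl^{-C}$, with the variables taken in the order $\xi,t$, so that $\xi$ depends only on $\gs'$. Put $d=\det(\D t/\D\gs'')$, and assume that $|\cC^\xi|\lap d$ for all $\xi$ occurring in the tower.

Then, after shrinking, there are $\tau$ and $z$ such that \textup{(F1)} and \textup{(F3)} hold with $k=0$ and $l=q$. Moreover, $|\det(\D z/\D t)|\simeq1/d$ on the image of $e$, and the Jacobian of $\tau^{-1}$ is at most $1$.
\end{Lem}

\begin{proof}
By Lemma \ref{towers}, the image of $e$ contains a tower $\Gamma$ of comparable volume, with the variables in the order $t,\xi$. Let $\tau$ be the first $q$ components of $\Gamma^{-1}$. They depend only on $t$, and $\tau^{-1}$ is a tower in $I^q$. After shrinking, $\Gamma^{-1}\circ e$ is defined, has Jacobian $\gap1$, and has derivatives $\lap1$. This gives (F1). When applying Proposition \ref{flows}, we tacitly restrict $\cC$ to the set where $\tau$ is defined and the coordinates in question are nondegenerate.

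We construct tame functions $z_1,z_2,\dots$ by induction, so that
\begin{equation}\label{zi}
|z_1|,\dots,|z_i|\lesssim1,\qquad|d_{\gs''}z_1\wedge\dots\wedge d_{\gs''}z_i|\gap1
\end{equation}
along $e$. Suppose that this has been done for some $i<q$. Complete $z_1,\dots,z_i$ by $q-i$ of the variables $t_j$ to coordinates $\tilde z$ on the fibers. Put $J=\det(\D\tilde z/\D t)$. After shrinking, $|J|$ is nearly equal to a constant $J_0>0$ along $e$. Also, there is a constant $r>0$ such that
\[
Y=r\,\D/\D\tilde z_q=de(\zeta),\qquad|\zeta|\simeq1 .
\]
The vector $\zeta$ points in the $\gs''$-directions, and $Y$ annihilates $z_1,\dots,z_i$.

Suppose that, along a subsequence, there is a tame $F$ with $|YF|\gap|F|>0$ on a set of $\gs$ of measure $\gap1$. We shrink so that $F$ is nearly constant, and divide $F$ by this constant. The result is a function $z_{i+1}$ satisfying \eqref{zi}.

We show that the opposite case cannot occur. In that case, for each fixed $j$ and all large $\gl$, every tame $F$ of level $j$ satisfies $|YF|\le\gL^{-j}|F|$ outside a set of measure $\gL^{-j}$. Then the same is true for some $j=j(\gl)\to\infty$. Put $R=\gL^{j(\gl)}$. The field $RY$ satisfies (F3), and it is a coordinate field for $(\tilde z,\xi)$ once $\tilde z_q$ is multiplied by a constant.

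Apply (T2) to $\cC$, $\tilde z$, $J$ and the components of $Y$. After shrinking, we normalize $h_0$, $h_1$ and $J$ by constants so that they are close to $1/2$ along $e$. Apply Proposition \ref{flows}(b), with $Z_1=RY$ and $W=0$, to these three functions and to $t_1,\dots,t_q$, on the part of $\cC$ where they are all bounded by $1$.

Start a trajectory of $RY$ at a point $e(\gs)$ where \eqref{allorders} holds. As long as it stays in $\{h_0h_1\ne0\}$, all these functions are analytic along it and are given by their Taylor series in time. For times up to $1/(10H)$ these series converge and change by at most $1/9$. Hence the trajectory does not leave $\{h_0h_1\ne0\}$ during that time. It therefore stays in $\cC$, with $|J|\le2J_0$.

Fix a generic $\gs'$ in the subcube obtained, and with it $\xi$. The map $\gs''\mapsto\tilde z$ has Jacobian $\simeq J_0d$, and its differential sends $\zeta/r$ to the last unit vector. So $\gs''\mapsto(\tilde z_1,\dots,\tilde z_{q-1})$ has a maximal minor $\simeq J_0d/r$. By \eqref{density}, its image has measure $\gap J_0d/r$. Over almost every point of that image, a trajectory supplies a $\tilde z_q$-interval of length $\gap Rr$. Hence
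\[
2J_0|\cC^\xi|\ge\bigl|\tilde z(\{t\in\cC^\xi:|J|\le2J_0\})\bigr|\gap RJ_0d .
\]
This contradicts $|\cC^\xi|\lap d$, because $R$ exceeds every fixed power of $\gL$.

So we reach \eqref{zi} with $i=q$. After shrinking, $z\circ e$ has derivatives $\lap1$ and $\gs''$-Jacobian $\simeq1$. Therefore $|\det(\D z/\D t)|\simeq1/d$, and $\D/\D z_i=de(\zeta_i)$ with $|\zeta_i|\lap1$. Now (F3) follows from \eqref{logder} applied to $F\circ e$.
\end{proof}

We return to the operator. A \emph{$q$-family on $I^m$} is a tame map
\[
\Psi=(y,b):I^q\times I^k\to I^m\times[-\gl^C,\gl^C],\qquad(t,u)\mapsto\Psi(t,u),
\]
together with a number $V>0$ such that $|\Psi^*(dy_1\wedge\dots\wedge dy_m)|\ge V$ almost everywhere. Here $u$ plays the role of $\xi$ in the definition of tameness, and $k=0$ is allowed. In particular, a $0$-family is simple. Define
\[
\cN_\Psi(x,s)=\bigl|\{(t,u):|\gl S(x,y(t,u))-s-b(t,u)|\le1\}\bigr|,
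\]
\[
\kappa(\Psi)=V^{1/2}\bigl\|\sup_s\cN_\Psi(\cdot,s)\bigr\|_{L^2(I^n)} .
\]
Replacing the tolerance $1$ by $2$ changes $\kappa$ by at most a factor of $2$. Families on $I^n$ are defined in the same way, with $x$ and $y$ interchanged.

\begin{Prop}\label{remove}
Let $\Psi$ be a $q$-family on one of the cubes $I^m$, $I^n$, with $q\ge1$ and $\kappa(\Psi)\ge\gl^{-C}$. Then there is a $(q-1)$-family $\Psi'$ on the other cube with $\kappa(\Psi')\gap\kappa(\Psi)$.
\end{Prop}

\begin{proof}
Suppose that $\Psi$ is a family on $I^m$. Put $\xi=(x,s)$, $N=n+1$ and $\omega=dx_1\wedge\dots\wedge dx_n$. For dyadic $\nu,d\in[\gl^{-C},1]$ consider the sets
\begin{gather*}
\cC=\bigl\{(t,\xi):\ |\{u:|\gl S(x,y(t,u))-s-b(t,u)|\le2\}|_*\ge\nu\bigr\},\\
\Xi=\{\xi:\ d\le|\cC^\xi|_*<2d\}.
\end{gather*}
The first is tame and the second is moderate.

For a given $x$, all $s$ in some interval of length $2$ have, with tolerance $2$, at least half of $\sup_s\cN_\Psi(x,s)$ incidences. Since $V\lap1$ by \eqref{density}, very small values can be neglected. So Lemma \ref{towers} and the pigeonhole principle give $\nu$ and $d$ with the following property. The set $A$ of those $x$ for which $\Xi$ contains an $s$-interval of length $\gL^{-C}$ satisfies
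\begin{equation}\label{pigeon}
\nu d\,(V|A|)^{1/2}\gap\kappa(\Psi).
\end{equation}
Choose one such interval for each $x\in A$, semialgebraically. The part of $\cC$ lying over these intervals has measure $\simeq d|A|$. Take a tower $e$ of comparable volume in it, with the variables in the order $x,s,t$. The product of its $x$-sides is at most $|A|$, its $s$-side is at most $1$, and the product of its $t$-sides is $\lap d$. So all three bounds are attained up to powers of $\gL$.

Thus Lemma \ref{fibers} applies, and (F2) holds with $W=|A|$. We have a frame of order $0$ in the tame set
\[
\cC\cap\{0<|\det(\D z/\D t)|\le\gL^C/d\}.
\]
Let $\psi:\cQ\to\cC$ be the map given by Proposition \ref{flows}(a) for this set. By Lemma \ref{regular} we may assume that $z\circ\psi$ is analytic and that the functions $Z_i\tau_j$ are nearly constant on $\cQ$. Put
\[
\eps=\min\bigl(1,\max_{i,j}|Z_i\tau_j|\bigr)>0,
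\]
evaluated at the center of $\cQ$. We may suppose that the maximum is attained for $j=1$.

Contract the sides of $\cQ$ in the $\tau$-directions by the factor $\eps$, and rescale the resulting box to the unit cube. In the new coordinates:

(1) all the $Z_i$ have components $\lap1$, and one of them has first component $\gap1$;

(2) $|\psi^*\omega|\gap\eps^q|A|$;

(3) the set $B'$ of values of $t$ on the cube has measure $\lap\eps^q$.

The fields $Z_i$ annihilate $\xi$, so their contractions with $\omega$ vanish. By (1), the bound (2) therefore remains true for the restriction of $\psi^*\omega$ to the hyperplane where the first coordinate equals $1/2$. Let $\Psi'$ be the restriction of $\xi\circ\psi$ to the middle half of this section, rescaled to a unit cube. It has bounded complexity in the $N$ variables $Q_j$, and it depends on only $q-1$ of the variables $\tau_j$. So it is a $(q-1)$-family on $I^n$, with $V'\gap\eps^q|A|$.

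Start from any point of this middle half. By (1), the commuting flows of $Z_1,\dots,Z_q$ stay in the cube for times $\gap1$, and they keep $\xi$ fixed. They sweep out a cube of side $\gap1$ in the coordinates $z$, on which $|\det(\D t/\D z)|\gap d$. Hence $|\cC^\xi\cap B'|\gap d$ for every $\xi$ in the image of $\Psi'$. By the definition of $\cC$ and Fubini's theorem,
\[
\int_{B'\times I^k}\sup_b\cN_{\Psi'}(y(t,u),b)\,dt\,du\gap\nu d .
\]
The image of Lebesgue measure on $B'\times I^k$ under $y$ has mass $\lap\eps^q$ by (3), and density $\lap1/V$ by \eqref{density}. So its density has $L^2$ norm $\lap(\eps^q/V)^{1/2}$. The Cauchy--Schwarz inequality now gives
\[
\kappa(\Psi')\gap(\eps^q|A|)^{1/2}\,\nu d\,(V/\eps^q)^{1/2}.
\]
The powers of $\eps$ cancel, and \eqref{pigeon} finishes the proof.
\end{proof}

\section{Proof of the theorems}

We begin with a trivial bound. Take $A=I^n$, $B=I^m$, $b=0$, and for $a$ a constant chosen by the pigeonhole principle. This shows that, for $D$ large enough,
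\begin{equation}\label{trivial}
K_D(\gl)\gtrsim1/\gl .
\end{equation}

\begin{proof}[Proof of Theorem \ref{testing}]
The second inequality is the usual deduction of sublevel set bounds from oscillatory ones. Take $\varphi\ge0$ with $\varphi\ge1$ on $[-1,1]$ and with bounded Fourier transform supported in $[-1,1]$. Then
\[
|E|\le\int_A\int_B\varphi(\gl S-a-b)\,dy\,dx\lesssim\sqrt{|A||B|}\int_{-1}^1\|T_{\theta\gl}\|\,d\theta,
\]
and $\|T_{-\mu}\|=\|T_\mu\|$.

Suppose that the first inequality fails for all $D$ and $C$. Then there are polynomials $S_j$ of the given degree and numbers $\gl_j\ge3$ such that
\begin{equation}\label{contra}
\|T_{\gl_j}\|>j(\log\gl_j)^jK_j(\gl_j).
\end{equation}
By \eqref{trivial} we have $\gl_j\to\infty$, and $\|T_{\gl_j}\|\ge1/\gl_j$ for large $j$. So Sections 2--5 apply to this sequence.

Take the configuration $(A,a,B,b)$ of Proposition \ref{moderateconf}. Since $|E|\le|A||B|$, we have $|E|\gap\gl^{-2}$. By Lemma \ref{towers} there is a dyadic $\nu$ such that the set
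\[
B'=\{y\in B:|\{x:(x,y)\in E\}|_*\ge\nu\}
\]
satisfies $\nu|B'|\gap|E|$. Let $\Gamma$ be a tower in $B'$ with Jacobian $V\simeq|B'|$. Then $\Psi=(\Gamma,b\circ\Gamma)$ is an $m$-family, and $\int_A\cN_\Psi(x,a(x))\,dx\ge\nu$. Therefore
\[
\kappa(\Psi)\ge\nu\,(V/|A|)^{1/2}\gap\frac{|E|}{\sqrt{|A||B'|}}\gap\|T\|.
\]

Apply Proposition \ref{remove} $m$ times. We obtain a $0$-family, which we again call $\Psi$, with $\kappa(\Psi)\gap\|T\|$. By symmetry we may assume that it is a family on $I^m$. It remains to turn it into a simple configuration.

Since $\Psi$ is simple, we can replace $|\cdot|$ by $|\cdot|_*$ in $\cN_\Psi$, and then take a dyadic level set and make a semialgebraic choice of $s$. This gives a number $d$, a simple set $A_1$ and a simple function $a_1$ such that
\[
\cN_\Psi(x,a_1(x))\ge d\ \text{ on }A_1,\qquad d\,(V|A_1|)^{1/2}\gap\|T\| .
\]
Put $\mathcal M(y,b)=|\{x\in A_1:|\gl S(x,y)-a_1(x)-b|\le1\}|$. Then $\int\mathcal M\circ\Psi\ge d|A_1|$. By \eqref{density} and the Cauchy--Schwarz inequality,
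\[
\bigl\|\sup_b\mathcal M\bigr\|_{L^2}\gap d\,|A_1|V^{1/2}.
\]
In the same way as before, we find a number $d_1$ and simple $B_1$, $b_1$ such that $\mathcal M(y,b_1(y))\ge d_1$ on $B_1$ and $d_1|B_1|^{1/2}\gap d\,|A_1|V^{1/2}$. The simple configuration $(A_1,a_1,B_1,b_1)$ has ratio at least
\[
d_1(|B_1|/|A_1|)^{1/2}\gap d\,(V|A_1|)^{1/2}\gap\|T\| .
\]
So $K_D(\gl)\gap\|T\|$ along a subsequence, for some fixed $D$. This contradicts \eqref{contra}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Consider first the operator on $I^n\times I^m$, with $D$ as in Theorem \ref{testing} and \eqref{trivial}. Put
\[
K^*(S,\gl)=\sup\frac{|E|_*}{\sqrt{(|A|_*+\gl^{-3})(|B|_*+\gl^{-3})}},
\]
the supremum being over configurations of complexity at most $D$. By \eqref{trivial}, a nearly extremal configuration for $K_D$ has $|A|,|B|,|E|\gtrsim\gl^{-2}$. So Lemma \ref{towers} shows that $K^*$ and $K_D$ agree up to a fixed power of $\log\gl$.

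The configurations of complexity at most $D$ form a semialgebraic family. Hence $K^*$ is a semialgebraic function of $\gl$ and the coefficients of $S$. For fixed $S$ we therefore have $K^*\sim c\gl^{-\gamma}$ as $\gl\to\infty$, with $c>0$. The exponent $\gamma$ belongs to a finite set of rational numbers depending only on $n$, $m$ and $\deg S$. By \eqref{trivial}, $\gamma\le1$.

The first inequality of Theorem \ref{testing} now gives \eqref{main1}, so that $\gamma\le\min(\delta,1)$. The second inequality, combined with \eqref{epsloss}, gives $\gamma\ge\min(\delta,1)$.

After an affine change of variables and a constant rescaling of $\gl$, this applies to the operator $T^{(r)}$ with kernel $e^{i\gl S}$ on $[-r,r]^{n+m}$. Its exponent $\gamma(r)$ is monotone in $r$ and takes finitely many values. So it equals a constant $\gamma$ for $0<r\le r_0$. Put $U=(-r_0,r_0)^{n+m}$.

Multiplying a kernel by a smooth function increases the norm by at most a constant factor, as one sees by expanding the function in a Fourier series. Let $\operatorname{supp}\chi\subset U$ and $\chi(0,0)\ne0$. Then for small $r$ the operator \eqref{operator} satisfies
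\[
\|T^{(r)}\|\lesssim\|T_\gl\|\lesssim\|T^{(r_0)}\| .
\]
This proves \eqref{main1} and the equality $\min(\delta,1)=\gamma$.

Finally, testing $T_\gl$ and its adjoint on the indicator of a ball of radius $c/\gl$ gives $\delta\le\min(n,m)/2$. Thus $\delta=\gamma$ whenever $\min(n,m)\le2$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BGZZ} S.~Basu, S.~Guo, R.~Zhang and P.~Zorin-Kranich, \emph{A stationary set method for estimating oscillatory integrals}, arXiv:2103.08844.

\bibitem{BPR} S.~Basu, R.~Pollack and M.-F.~Roy, \emph{Algorithms in real algebraic geometry}, 2nd ed., Springer, 2006.

\bibitem{BN} G.~Binyamini and D.~Novikov, \emph{Complex cellular structures}, Ann. of Math. \textbf{190} (2019).

\bibitem{Bru} A.~Brudnyi, \emph{A Bernstein-type inequality for algebraic functions}, Indiana Univ. Math. J. \textbf{46} (1997).

\bibitem{CLY} C.-H.~Cho, J.~B.~Lee and C.~W.~Yang, \emph{Sharp $L^2$ estimates for $(2+1)$-dimensional oscillatory integral operators with homogeneous binomial phases}, arXiv:2608.08683.

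\bibitem{Gr} M.~Greenblatt, \emph{Sharp $L^2$ estimates for one-dimensional oscillatory integral operators with $C^\infty$ phase}, Amer. J. Math. \textbf{127} (2005).

\bibitem{GPT} A.~Greenleaf, M.~Pramanik and W.~Tang, \emph{Oscillatory integral operators with homogeneous polynomial phases in several variables}, J. Funct. Anal. \textbf{244} (2007).

\bibitem{GS} A.~Greenleaf and A.~Seeger, \emph{Oscillatory and Fourier integral operators with degenerate canonical relations}, arXiv:math/0205105.

\bibitem{Gress} P.~T.~Gressman, \emph{Geometric averaging operators and nonconcentration inequalities}, arXiv:1906.04599.

\bibitem{Hor} L.~H\"ormander, \emph{Oscillatory integrals and multipliers on $FL^p$}, Ark. Mat. \textbf{11} (1973).

\bibitem{LT} J.~Lang and W.~Tang, \emph{Decay rates for $(2+1)$-dimensional oscillatory integral operators with homogeneous polynomial phases}, arXiv:2608.06178.

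\bibitem{PS} D.~H.~Phong and E.~M.~Stein, \emph{The Newton polyhedron and oscillatory integral operators}, Acta Math. \textbf{179} (1997).

\bibitem{Ry} V.~S.~Rychkov, \emph{Sharp $L^2$ bounds for oscillatory integral operators with $C^\infty$ phases}, Math. Z. \textbf{236} (2001).

\bibitem{See} A.~Seeger, \emph{Degenerate Fourier integral operators in the plane}, Duke Math. J. \textbf{71} (1993).

\bibitem{Tang} W.~Tang, \emph{Decay rates of oscillatory integral operators in ``$1+2$'' dimensions}, Forum Math. \textbf{18} (2006).

\bibitem{TW} T.~Tao and J.~Wright, \emph{$L^p$ improving bounds for averages along curves}, J. Amer. Math. Soc. \textbf{16} (2003).

\bibitem{Won} R.~Wongkew, \emph{Volumes of tubular neighbourhoods of real algebraic varieties}, Pacific J. Math. \textbf{159} (1993).

\bibitem{Xu} S.~Xu, \emph{Sharp decay estimates for $(2+1)$-dimensional oscillatory integral operators via Newton height}, arXiv:2607.16185.

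\bibitem{Yom} Y.~Yomdin, \emph{Volume growth and entropy}, Israel J. Math. \textbf{57} (1987).

\end{thebibliography}

\end{document}
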